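\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\uno{\mathbf 1}
\newcommand\Mbd{\mathcal M_\rho}
\newcommand\Rbd{\mathcal R}
\newcommand\GG{\mathcal G}
\newcommand\Sl{\mathcal S}
\newcommand\wM{\widetilde M}
\newcommand\ol{\overline}
\newcommand\ep{\varepsilon}
\newcommand\supp{\operatorname{\sf supp}}
\newcommand\dist{\operatorname{\sf dist}}

\numberwithin{equation}{section}
\newtheoremstyle{mythm}{9pt}{9pt}{\itshape}{0pt}{\bfseries}{}{ }
  {\thmnumber{(#2)}\thmname{ #1}\thmnote{ #3}}
\newtheoremstyle{mydef}{9pt}{9pt}{\normalfont}{0pt}{\bfseries}{}{ }
  {\thmnumber{(#2)}\thmname{ #1}\thmnote{ #3}}
\theoremstyle{mythm}
\newtheorem{thm}[equation]{Theorem.}
\newtheorem{pro}[equation]{Proposition.}
\newtheorem{lem}[equation]{Lemma.}
\theoremstyle{mydef}
\newtheorem{dfn}[equation]{Definition.}
\newtheorem{que}[equation]{Questions.}

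\begin{document}
\title{Generic ratio limits on groups and covering manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60G50; 60J50, 58J35}

\begin{abstract}
On every countable group, almost every random walk with full support
satisfies the strong ratio limit theorem, and the limit is the gradient of the
spectral radius. On every normal covering of a closed manifold, Davies' conjecture
on ratios of the heat kernel holds for a generic metric in each conformal class,
and for a generic periodic potential. The proofs use no local limit theorem and no
hypothesis on the group. For symmetric random walks, we also represent the
ratio limit over the $\rho\,$-Martin boundary.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Consider a countably infinite group $\Gamma$ with identity $e$, and a probability
measure $\mu$ on $\Gamma$. We always assume that $\mu(e)>0$ and that the support of
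$\mu$ generates $\Gamma$ as a semigroup. The associated random walk has $n$-step
transition probabilities $p^{(n)}(x,y)=\mu^{(n)}(x^{-1}y)$, where $\mu^{(n)}$ is the
convolution power, and spectral radius $\rho=\rho(\mu)=\lim_n p^{(n)}(e,e)^{1/n}$. It has
the \emph{strong ratio limit property} if
\begin{equation}\label{eq:rl}
h(x,y)=\lim_{n\to\infty}\frac{p^{(n)}(x,y)}{p^{(n)}(e,e)}
\quad\text{exists in $(0,\infty)$ for all }x,y\in\Gamma .
\end{equation}
In that case, the kernel $H(x,y)=h(x,y)/h(e,y)$ gives rise to the ratio limit boundary
of {\sc Dor-On}~\cite{Dor} and {\sc Woess}~\cite{Wo}. In \cite{Wo}, this boundary is
identified with the $\rho\,$-Martin boundary for random walks on trees and hyperbolic
groups, and it is asked how far this extends. Before that comes the question whether
\eqref{eq:rl} holds at all; compare with {\sc Dor-On, Dussaule and
Gekhtman}~\cite[\S 2]{DDG}.

For amenable groups, ratio limit theorems are due to {\sc Avez}~\cite{Av} and, without
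symmetry, to {\sc Dougall and Sharp}~\cite{DS}. On non-amenable groups,
\eqref{eq:rl} has been deduced from local limit theorems, such as those of
{\sc Lalley}~\cite{La} for free groups, {\sc Gou\"ezel}~\cite{Gou} for hyperbolic groups and
{\sc Dussaule}~\cite{Dus} for relatively hyperbolic groups. These depend on tree-like
geometry. The last section of \cite{Wo} points to the lack of a method which reaches the
ratio limit directly. We give such a method. It applies to all groups, at the price of
leaving out a negligible set of parameters.

In the following statement, $\rho$ is extended in the obvious way to measures whose total
mass is not $1$; see \S\ref{sec:convex}.

\begin{thm}\label{thm:groups}
Let $S\ni e$ generate $\Gamma$ as a semigroup. Let $U_x\,$, $x\in S$, be positive
random variables with non-atomic distributions and $\sum_x U_x<\infty$ almost surely.
Suppose that one of the following holds.
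\begin{itemize}
\item[(i)] The $U_x$ are independent. In this case, put $E_x=\{x\}$.
\item[(ii)] $S=S^{-1}$ and $U_x=U_{x^{-1}}\,$, and the variables attached to the
different sets $E_x=\{x,x^{-1}\}$ are independent.
\end{itemize}
Let $\mu(x)=U_x\big/\sum_yU_y$ for $x \in S$. Then almost surely, for all $x\in S$,
$$
\lim_{n\to\infty}\frac{p^{(n)}(x,e)}{p^{(n)}(e,e)}
=\frac1{|E_x|}\,\frac{d}{ds}\Big|_{s=0}\rho\bigl(\mu+s\,\uno_{E_x}\bigr)\in(0,\infty).
$$
In particular, if $S=\Gamma$, the strong ratio limit property holds almost surely.
\end{thm}

The $U_x$ may decay as fast as we please. Thus, every finite range random walk is a
limit of walks which satisfy \eqref{eq:rl} and have arbitrarily light tails. For finite
$S$, the theorem applies to Lebesgue almost every $\mu$ with support $S$, but it then
yields the limits only for $x\in S$. The reason is that the spectral radius detects
the ratio limit only at those points where $\mu$ is allowed to vary.

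Our main result overcomes this obstacle in the continuous setting, where the operators,
as well as their perturbations, are local. Let $p_t(x,y)$ be the heat kernel of a
Schr\"odinger operator on a connected Riemannian manifold with root $o$.
{\sc Davies}~\cite{Da} conjectured that
\begin{equation}\label{eq:davies}
\lim_{t\to\infty}\frac{p_t(x,y)}{p_t(o,o)}
\quad\text{exists in $(0,\infty)$ for all }x,y .
\end{equation}
Some homogeneity is needed: {\sc Kozma}~\cite{Ko} gave a counterexample among graphs,
and {\sc Li}~\cite{Li} one among warped products. Property \eqref{eq:davies} is known for
symmetric spaces, see {\sc Anker, Bougerol and Jeulin}~\cite{ABJ}, and in several cases
where the positive eigenfunction at the bottom of the spectrum is unique, see
{\sc Pinchover}~\cite{Pi}. {\sc Ledrappier and Lim}~\cite{LL} obtained it for universal
coverings of closed, negatively curved manifolds, again by way of a local limit theorem.

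\begin{thm}\label{thm:main}
Let $M$ be a closed, connected smooth manifold of dimension $d\ge2$, and let $\wM\to M$ be any
connected normal covering. Lift a metric $g$ and a real potential $V$ from $M$ to $\wM$. The
heat kernel of $-\Delta_g+V$ on $\wM$ satisfies \eqref{eq:davies}, locally uniformly with all
derivatives, in each of the following cases.
\begin{itemize}
\item[(a)] $V=0$, and $g$ belongs to a certain dense $G_\delta$ set of smooth metrics on
$M$. That set meets every conformal class in a dense $G_\delta$ subset of the class.
\item[(b)] $g$ is arbitrary, and $V$ belongs to a certain dense $G_\delta$ subset of
$C^\infty(M)$, which depends on $g$.
\end{itemize}
All topologies are the $C^\infty$ ones.
\end{thm}

In particular, Davies' conjecture holds on the universal covering of a generic closed
Riemannian manifold, whatever its fundamental group and its curvature.

The proof has two parts. Differentiating the bottom of the spectrum shows that
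generically, all limit points of the normalised heat kernel agree on the diagonal. The
second part shows that generically, the diagonal determines the whole kernel. For this
we add a small, rapidly oscillating potential, which transfers the off-diagonal
derivatives of a kernel to high Fourier modes of its diagonal.

The first part, like Theorem~\ref{thm:groups}, adapts a classical idea. In statistical
mechanics, one differentiates a limit of convex functions ({\sc Griffiths}~\cite{Gr}) and
obtains generic uniqueness of equilibrium states (see {\sc Israel}~\cite{Is});
{\sc Ma\~n\'e}~\cite{Ma} argues similarly for minimising measures of Lagrangians. The second
part is in the spirit of the generic properties of eigenfunctions found by
{\sc Uhlenbeck}~\cite{Uh}, {\sc Privat and Sigalotti}~\cite{PS} and, for band edges of periodic
operators in $\R^d$, {\sc Tao and Yang}~\cite{TY}. Those results concern eigenvalues and Bloch
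bands, while our kernels may be superpositions of infinitely many eigenfunctions
which are not square integrable.

Theorem~\ref{thm:groups} is proved in \S\ref{sec:convex}. In \S\ref{sec:martin} we return to
the question of \cite{Wo}: for symmetric walks on any group, the ratio limit and
$\rho\,$-Martin boundaries agree on the support of a measure which represents $h$. The proof of
Theorem~\ref{thm:main} is independent of those two sections. It occupies
\S\ref{sec:cover} (limit kernels), \S\ref{sec:osc} (the oscillating potential) and
\S\ref{sec:generic} (the category argument). We close with some remarks and questions
in \S\ref{sec:final}.

\section{Preliminaries; convexity of the spectral radius}\label{sec:convex}

\noindent\textbf{A. Weights}
\\[5pt]
A \emph{weight} is a summable function $w:\Gamma\to[0,\infty)$ with $w(e)>0$ whose support
generates $\Gamma$ as a semigroup. The sequence $w^{(n)}(e)$ is positive and
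supermultiplicative, so that
$$
\rho(w)=\lim_n w^{(n)}(e)^{1/n}=\sup_n w^{(n)}(e)^{1/n}\in(0,\infty)
$$
exists. We have $\rho(cw)=c\,\rho(w)$ for $c>0$, and
\begin{equation}\label{eq:shift}
\rho(w+s\,\delta_e)=\rho(w)+s\quad\text{for }s>-w(e).
\end{equation}
Indeed, for $0<\ep<\rho(w)$ there is $c_\ep>0$ with
$c_\ep(\rho(w)-\ep)^k\le w^{(k)}(e)\le\rho(w)^k$ for all $k$. The binomial theorem
gives \eqref{eq:shift} for $s\ge0$. For $s<0$, exchange the two weights.

The convexity in the next proposition is that of {\sc Kingman}~\cite{Ki}. Statement (b) is
a theorem of {\sc Gerl}~\cite{Ge}, which here comes with the same proof.

\begin{pro}\label{pro:diff}
Let $w$ be a weight, $E$ a finite subset of its support, and $w_t=w\cdot\exp(t\,\uno_E)$.
\begin{itemize}
\item[(a)] The function $\phi(t)=\log\rho(w_t)$ is convex on $\R$.
\item[(b)] $w^{(n+1)}(e)/w^{(n)}(e)\to\rho(w)$.
\item[(c)] If $\phi$ is differentiable at $0$, then
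$$
\lim_{n\to\infty}\sum_{x\in E}w(x)\,\frac{w^{(n)}(x^{-1})}{w^{(n)}(e)}
=\frac d{dt}\Big|_{t=0}\rho(w_t).
$$
\end{itemize}
\end{pro}

\begin{proof}
We have $w_t^{(n)}(e)=\sum_{k=0}^n c_{n,k}\exp(kt)$, where $c_{n,k}\ge0$ is the total weight of the
words of length $n$ with product $e$ and exactly $k$ letters in $E$. Hence
$\phi_n(t)=\frac1n\log w_t^{(n)}(e)$ is smooth and convex. Since $\phi_n\to\phi$
pointwise, (a) follows.

Words with product $e$ are stable under cyclic permutations. Therefore each of the $n$
positions contributes equally to the derivative, and
$$
\phi_n'(0)=\sum_{x\in E}w(x)\,\frac{w^{(n-1)}(x^{-1})}{w^{(n)}(e)}\,.
$$
For $t>0$, the number $\phi_n'(0)$ lies between $\bigl(\phi_n(0)-\phi_n(-t)\bigr)/t$ and
$\bigl(\phi_n(t)-\phi_n(0)\bigr)/t$. Letting first $n\to\infty$ and then $t\to0$, we see that
$\phi_n'(0)\to\phi'(0)$ whenever the latter exists.

For $E=\{e\}$, it exists and equals $w(e)/\rho(w)$ by \eqref{eq:shift}. This is (b).
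For general $E$, multiply $\phi_n'(0)$ by $w^{(n)}(e)/w^{(n-1)}(e)$ and use (b) to get (c).
\end{proof}

\noindent\textbf{B. Proof of Theorem \ref{thm:groups}}
\\[5pt]
Let $w(y)=U_y$ on $S$ and $w=0$ elsewhere. Fix $x\in S$, put $E=E_x\,$, and condition on all
$U_y$ with $y\notin E$. By Proposition~\ref{pro:diff}(a), $\log\rho(w)$ is a convex function of
$\log U_x\,$. It is differentiable outside a countable set, which $\log U_x$ avoids
almost surely. Differentiability is a Borel event, because $\rho$ is a Borel function of the
weight and the one-sided derivatives are limits of difference quotients. By
Fubini's theorem, it holds almost surely, and then also for all $x\in S$ simultaneously.

Normalising $w$ to $\mu$ does not affect differentiability. We apply
Proposition~\ref{pro:diff}(c) to $\mu$. The sum on its left hand side is
$|E|\,\mu(x)\,p^{(n)}(x,e)/p^{(n)}(e,e)$; in case (ii) this uses symmetry. The right hand side is
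$\mu(x)\frac d{ds}\big|_{s=0}\rho(\mu+s\uno_E)$. This proves the formula. The limit is
positive by Proposition~\ref{pro:diff}(b), since
$p^{(n)}(x,e)\ge p^{(k)}(x,e)\,p^{(n-k)}(e,e)$ and $p^{(k)}(x,e)>0$ for some $k$. Finally,
$p^{(n)}(x,y)=p^{(n)}(y^{-1}x,e)$ gives \eqref{eq:rl} when $S=\Gamma$. \qed

\section{Symmetric random walks and the Martin boundary}\label{sec:martin}

In this section $\mu$ is symmetric, with arbitrary range. Write
$Pf(y)=\sum_s\mu(s)f(ys)$. We call $v:\Gamma\to(0,\infty)$ \emph{superharmonic} if
$Pv\le\rho\,v$. In that case
\begin{equation}\label{eq:har}
\mu^{(k)}(x)\,v(yx)\le\rho^k\,v(y)\quad\text{for all }x,y,k .
\end{equation}
Let $F(x,y)=\sum_{n \ge 0} f^{(n)}(x,y)\rho^{-n}$, where $f^{(n)}(x,y)$ is the probability that the walk
from $x$ first visits $y$ at time $n$. This is finite \cite[Lemma 3.66]{WMarkov}, and
$F(\cdot,e)$ is superharmonic. The \emph{$\rho\,$-Martin kernel} is $K(x,y)=F(x,y)/F(e,y)$.

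By \eqref{eq:har}, each $K(x,\cdot)$ is bounded. The \emph{$\rho\,$-Martin boundary} $\Mbd$ is
the compact set of all pointwise limits $K(\cdot,\xi)$ of $K(\cdot,y)$ as $y$ leaves every
finite set. The union $\Gamma\sqcup\Mbd$ is a compact metrisable $\Gamma$-space in which the
points of $\Gamma$ are isolated. If \eqref{eq:rl} holds, then $h(\cdot,e)$ is superharmonic by
Fatou's lemma and Proposition~\ref{pro:diff}(b). The \emph{ratio limit boundary} $\Rbd$ is then
obtained from $H$ in the same way. See \cite[\S\S 1--2]{Wo}.

A Borel probability measure $\nu$ on $\Mbd$ is called \emph{conformal} if
$d(x\nu)/d\nu=K(x,\cdot)^2$ for all $x\in\Gamma$. We put
$$
h_\nu(x,y)=\int K(x,\xi)\,K(y,\xi)\,d\nu(\xi).
$$
In negative curvature, such a measure and such a formula appear in \cite{LL}. Let $Y_n$ be
the position at time $n$ of the walk which starts at $e$ and is conditioned to be at $e$ at
time $2n$.

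\begin{thm}\label{thm:martin}
Let $\mu$ be symmetric.
\begin{itemize}
\item[(a)] The weak limit points of the distributions of $Y_n$ are conformal measures.
The pointwise limit points of $p^{(n)}(\cdot,\cdot)/p^{(n)}(e,e)$ are precisely the corresponding
kernels $h_\nu\,$. In particular, if there is only one conformal measure, then
\eqref{eq:rl} holds.
\item[(b)] Suppose that \eqref{eq:rl} holds. Then $H(x,Y_n)-K(x,Y_n)\to0$ in mean square
for every $x$. If $\nu$ is a limit point as in \emph{(a)}, then $h=h_\nu\,$, and for every
$\xi\in\supp\nu$ there is $\eta\in\Rbd$ with $H(\cdot,\eta)=K(\cdot,\xi)$.
\end{itemize}
\end{thm}

\begin{proof}
The function $f_n=\mu^{(n)}\big/\sqrt{\mu^{(2n)}(e)}$ is a unit vector in $\ell^2(\Gamma)$, it
satisfies $f_n(y^{-1})=f_n(y)$, and $f_n^2$ is the distribution of $Y_n\,$. By
Proposition~\ref{pro:diff}(b), $\langle P^kf_n,f_n\rangle\to\rho^k$ for each $k$. The cases $k=1,2$ give
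$\|Pf_n-\rho f_n\|\to0$.

Let $v$ be superharmonic. Expanding the square and using symmetry, we get the usual
ground state identity
\begin{multline*}
\frac12\sum_{y,s}\mu^{(k)}(s)\frac{v(y)}{v(ys)}
\Bigl(f_n(ys)-\frac{v(ys)}{v(y)}f_n(y)\Bigr)^2\\
=\sum_yf_n(y)^2\,\frac{P^kv(y)}{v(y)}-\langle P^kf_n,f_n\rangle .
\end{multline*}
The right hand side is at most $\rho^k-\langle P^kf_n,f_n\rangle$, which tends to $0$. Given $x$, choose
$k$ with $\mu^{(k)}(x)>0$ and keep only the terms with $s=x$. By \eqref{eq:har},
\begin{equation}\label{eq:key}
\sum_y\Bigl(f_n(yx)-\frac{v(yx)}{v(y)}f_n(y)\Bigr)^2\to0 .
\end{equation}

We claim that $f_n\to0$ pointwise. Otherwise a subsequence has a non-zero pointwise limit
$f\in\ell^2(\Gamma)$. By \eqref{eq:key}, $f$ is a positive multiple of every superharmonic function. Left
translates of superharmonic functions are superharmonic. So each left translate of
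$f$ is a positive multiple of $f$, and it equals $f$ because the norms agree. Then $f$ is constant,
which is impossible on an infinite group. Thus every limit point $\nu$ is carried by $\Mbd\,$.

Put $f_n^x(y)=f_n(x^{-1}y)$. In \eqref{eq:key}, take $v=F(\cdot,e)$ and replace $y$ by $y^{-1}$. This gives
\begin{equation}\label{eq:keyK}
\bigl\|f_n^x-K(x,\cdot)f_n\bigr\|\to0 .
\end{equation}
For continuous $\varphi$ on $\Gamma\sqcup\Mbd\,$, it follows that
$$
\sum_y\varphi(xy)f_n(y)^2=\sum_y\varphi(y)f_n^x(y)^2=\sum_y\varphi(y)K(x,y)^2f_n(y)^2+o(1).
$$
Hence $\nu$ is conformal. Also by \eqref{eq:keyK},
$$
\frac{p^{(2n)}(x,y)}{p^{(2n)}(e,e)}=\langle f_n^x,f_n^y\rangle
=\mathsf E\bigl(K(x,Y_n)K(y,Y_n)\bigr)+o(1).
$$
At time $2n+1$ the ratio is $\langle Pf_n^x,f_n^y\rangle/\langle Pf_n,f_n\rangle
=\langle f_n^x,f_n^y\rangle+o(1)$. Weak compactness now yields (a).

Under \eqref{eq:rl}, we may also take $v=h(\cdot,e)$, and get \eqref{eq:keyK} with $H$ in
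the place of $K$. Subtracting gives the mean square convergence, and $h=h_\nu$ follows from (a). Let
$\xi\in\supp\nu$. Along the subsequence which defines $\nu$, each neighbourhood of $\xi$ contains
$Y_n$ with probability bounded away from $0$ for large $n$. We can therefore choose
$y_j\to\xi$ such that $H(x,y_j)-K(x,y_j)\to0$ for every $x$. Then $H(\cdot,y_j)\to K(\cdot,\xi)$,
which completes the proof of (b).
\end{proof}

In the terminology of \cite{Wo}, the two boundaries coincide analytically on the compact
$\Gamma$-invariant set $\supp\nu$. By Theorem~\ref{thm:groups}, this applies to almost every
symmetric walk with full support. For spectrally non-degenerate walks on relatively hyperbolic groups,
an embedding of this kind was obtained in \cite{DDG}. One cannot replace $\supp\nu$ by $\Mbd$ in
general: on amenable groups $\Rbd$ is a point, while $\Mbd$ may be infinite \cite[\S 1]{Wo}.

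\section{Covering manifolds}\label{sec:cover}

We fix $\wM\to M$ as in Theorem~\ref{thm:main}, with deck group $\Gamma$ and a relatively
compact measurable fundamental domain $D$. Functions and metrics on $M$ are identified with their
lifts. A \emph{parameter} is a pair $\theta=(g,V)$ of a smooth metric and a smooth real function on
$M$. It determines the volume $dv$, the self-adjoint operator $L=-\Delta+V$ on $L^2(\wM)$, where
$\Delta=\operatorname{div}\operatorname{grad}$, and the bottom of the spectrum
$$
\lambda=\lambda(\theta)=\inf_{0\ne\psi\in C_c^\infty(\wM)}
\frac{\int(|\nabla\psi|^2+V\psi^2)\,dv}{\int\psi^2\,dv}\,.
$$
Inequalities between operators refer to their quadratic forms on $C_c^\infty(\wM)$.

\medskip
\noindent\textbf{A. Ground kernels}

\begin{dfn}\label{def:ground}
A \emph{ground kernel} for $\theta$ is a smooth real function $h$ on $\wM\times\wM$ with the
following properties.
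\begin{itemize}
\item[(i)] $h$ is symmetric and positive semidefinite, and $h(\gamma x,\gamma y)=h(x,y)$ for
$\gamma\in\Gamma$. Its diagonal $\bar h(x)=h(x,x)$, a function on $M$, has $\int_M\bar h\,dv=1$.
\item[(ii)] $Lh(\cdot,y)=\lambda\,h(\cdot,y)$ for every $y$.
\item[(iii)] If $W\in C^\infty(M)$ and $L-\lambda+W\ge0$, then $\int_MW\,\bar h\,dv\ge0$.
\end{itemize}
We write $\GG(\theta)$ for the set of ground kernels.
\end{dfn}

We shall use repeatedly that a positive semidefinite kernel satisfies
$q(x,y)^2\le q(x,x)\,q(y,y)$. If $q$ is also $\Gamma$-invariant, this gives
\begin{equation}\label{eq:CS}
\|q\|_{L^2(\gamma D\times\gamma'D)}\le\int_Dq(x,x)\,dv\quad\text{for all }\gamma,\gamma'\in\Gamma .
\end{equation}

\begin{lem}\label{lem:limit}
Let $p_t$ be the kernel of $e^{-tL}$ and $Z(t)=\int_Dp_t(x,x)\,dv$. Every sequence
$t_n\to\infty$ has a subsequence along which $p_t/Z(t)$ converges, locally uniformly with all
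derivatives, to a strictly positive ground kernel. In particular, if $\GG(\theta)$ has only one
element, then \eqref{eq:davies} holds in that sense of convergence.
\end{lem}

\begin{proof}
For $j\ge0$, the kernel $q_{j,t}$ of $(L-\lambda)^je^{-tL}$ is smooth, $\Gamma$-invariant and
positive semidefinite. Let $\Pi$ be the spectral resolution of $L$, and let
$\sigma(I)=\operatorname{tr}\bigl(\uno_D\Pi(I)\uno_D\bigr)$ be the density of states. Then
$$
\int_Dq_{j,t}(x,x)\,dv=\int_{[\lambda,\infty)}(s-\lambda)^je^{-ts}\,d\sigma(s).
$$
If $\sigma(I)=0$, then $\Pi(I)\uno_D=0$, and $\Pi(I)=0$ by invariance. Hence
$\lambda\in\supp\sigma$. Splitting the integral at $\lambda+\ep$ and using
$Z(t)\ge\sigma([\lambda,\lambda+\frac\ep2])\,e^{-t(\lambda+\ep/2)}$, we obtain
\begin{equation}\label{eq:moments}
\frac1{Z(t)}\int_Dq_{j,t}(x,x)\,dv\to0\quad\text{as }t\to\infty,\quad\text{for each }j\ge1 .
\end{equation}
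Now $(L_x+L_y-2\lambda)^jp_t=2^jq_{j,t}\,$. By \eqref{eq:CS}, \eqref{eq:moments} and interior
elliptic estimates on $\wM\times\wM$, all derivatives of $p_t/Z(t)$ are locally bounded as $t\to\infty$. So
a subsequence converges to some $h$, which clearly satisfies (i). Property (ii) follows from
$(L_x-\lambda)p_t=q_{1,t}\,$, \eqref{eq:CS} and \eqref{eq:moments}. As $h\ge0$ and
$h\not\equiv0$, the strong maximum principle on $\wM\times\wM$ gives $h>0$.

For (iii), test $L-\lambda+W\ge0$ on the function $p_{t/2}(\cdot,z)$, which lies in the domain
of $L$, and integrate over $z\in D$. By invariance, the integral of $W(x)\,p_{t/2}(x,z)^2$ over
$\wM\times D$ equals its integral over $D\times\wM$. Therefore
$$
0\le\int_Dq_{1,t}(z,z)\,dv+\int_DW(x)\,p_t(x,x)\,dv .
$$
Divide by $Z(t)$ and pass to the limit.
\end{proof}

\begin{lem}\label{lem:zero}
If $V=0$ and $\lambda=0$, then the only ground kernel is the constant $1/\operatorname{vol}(M)$.
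\end{lem}

\begin{proof}
For $h\in\GG(\theta)$, the bilinear form $b_x=\nabla_x\nabla_yh|_{y=x}$ is positive
semidefinite. As $h$ is harmonic in each variable, $\Delta\bar h=2\operatorname{tr}b$. Integrating
over $M$ gives $b=0$. For a tangent vector $X$ at $x$, the Cauchy--Schwarz inequality for $h$
yields $\bigl(Xh(\cdot,y)\bigr)^2\le b_x(X,X)\,h(y,y)=0$. So $h$ is constant.
\end{proof}

\noindent\textbf{B. Dependence on the parameter}

\begin{lem}\label{lem:compact}
Let $\theta_n\to\theta$ in the $C^2$ topology and $h_n\in\GG(\theta_n)$. Then
$\lambda(\theta_n)\to\lambda(\theta)$, and a subsequence of $(h_n)$ converges locally uniformly to an
element of $\GG(\theta)$. If $\theta_n=\theta$ for all $n$, then all derivatives converge as well.
\end{lem}

\begin{proof}
We mark the objects which belong to $\theta_n$ with an index $n$. The ratios of the volume
elements, and of the norms of covectors, tend to $1$ uniformly on $\wM$. So the variational formula
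gives $\lambda_n\to\lambda$. By \eqref{eq:CS}, the $h_n$ are locally bounded in $L^2$. They solve
$(L_{n,x}+L_{n,y}-2\lambda_n)h_n=0$, so that interior estimates bound them locally in $C^{2,\alpha}$, and
in every $C^k$ if the parameter is fixed. A limit $h$ satisfies (i) and (ii), and is smooth by
elliptic regularity.

Suppose that $L-\lambda+W\ge0$, and let $\ep>0$. There are $\eta_n\to0$ such that for all
$\psi\in C_c^\infty(\wM)$,
$$
\int|\nabla\psi|_n^2\,dv_n\ge(1-\eta_n)\int|\nabla\psi|^2\,dv
\ge-(1-\eta_n)\int(V-\lambda+W)\,\psi^2\,dv .
$$
For large $n$, independently of $\psi$, the last expression is at least
$-\int(V_n-\lambda_n+W+\ep)\psi^2\,dv_n\,$. Thus $L_n-\lambda_n+W+\ep\ge0$, and
$\int_MW\bar h_n\,dv_n\ge-\ep$. Letting $n\to\infty$ and $\ep\to0$ gives (iii).
\end{proof}

\section{Oscillating potentials}\label{sec:osc}

This section contains the main step, which is local. We fix $\theta$, and hence $L$ and
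$\lambda$. Let $B\subset\wM$ be an open coordinate ball whose closure lies in the chart and projects
injectively to $M$. Choose a smaller open ball $B'$ and a real function $\chi\in C_c^\infty(B)$ with $\chi=1$ on
$B'$. For an integer $N\ge1$ and $\tau\ge1$, we define in those coordinates
\begin{equation}\label{eq:W}
W_\tau(x)=\chi(x)\sum_{\omega\in\Omega}e^{i\tau\,\omega\cdot x},\qquad
\Omega=\{\omega\in\Z^d:0<\|\omega\|_\infty\le N^2\}.
\end{equation}
This function is real, and $\|W_\tau\|_{C^m}=O(\tau^m)$ for each $m$. All estimates in this section are for
$\tau\to\infty$ with $N$ fixed.

\begin{pro}\label{pro:osc}
Let $r\ge N+2$. Suppose that for a sequence of values $\tau\to\infty$ we are given real numbers
$\lambda_\tau\to\lambda$, functions $R_\tau\in C^\infty(\ol B)$ with
$\|R_\tau\|_\infty=O(\tau^{-r-N-2})$, and symmetric kernels $k_\tau\in C^\infty(\ol B\times\ol B)$ such that
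$$
\bigl(L-\lambda_\tau+\tau^{-r}W_\tau+R_\tau\bigr)\,k_\tau(\cdot,y)=0
\quad\text{and}\quad k_\tau(y,y)=0\qquad\text{for all }y\in\ol B .
$$
If $k_\tau\to k$ uniformly, then $k$ is smooth in $B\times B$, and for every $y\in B'$, all
derivatives of $k(\cdot,y)$ of order less than $N$ vanish at $y$.
\end{pro}

\begin{proof}
Write $\delta=\tau^{-r}$, $A_\tau=L-\lambda_\tau$ and $U_\tau=\delta W_\tau+R_\tau\,$.

\smallskip\noindent
\emph{Step 1. Removing the perturbation.}
By strict domain monotonicity, the lowest Dirichlet eigenvalue of $L$ on $B$ exceeds
$\lambda$. For large $\tau$, the Dirichlet inverse $G_\tau$ of $A_\tau$ on $B$ therefore exists
and is bounded on $C(\ol B)$, uniformly in $\tau$. Put $J_\tau u=u+G_\tau(U_\tau u)$. If
$(A_\tau+U_\tau)u=0$, then $A_\tau J_\tau u=0$.

Let $\hat k_\tau$ be obtained by applying $J_\tau$ to $k_\tau$ in both variables. These two
operations commute. Hence $\hat k_\tau$ is symmetric and is annihilated by $A_\tau$ in each variable, and
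$\|\hat k_\tau-k_\tau\|_\infty=O(\delta)$. The operators $A_\tau$ do not oscillate, so that
interior estimates give
\begin{equation}\label{eq:smooth}
\hat k_\tau\to k\quad\text{with all derivatives, on compact subsets of }B\times B .
\end{equation}
In particular, $k$ is smooth and $(L-\lambda)k(\cdot,y)=0$.

We expand $\hat k_\tau$ on the diagonal. The term of order $0$ vanishes by hypothesis, and the
two linear terms are equal by symmetry. Thus
$$
\hat k_\tau(y,y)=2\,G_\tau\bigl[U_\tau\,k_\tau(\cdot,y)\bigr](y)+O(\delta^2).
$$
Replacing $U_\tau$ by $\delta W_\tau$ costs $O(\delta\,\tau^{-N-2})$, and replacing $k_\tau$ by
$\hat k_\tau$ costs $O(\delta^2)$. Since $\delta\le\tau^{-N-2}$, we get, uniformly in $y$,
\begin{equation}\label{eq:diag}
\tfrac12\,\tau^r\,\hat k_\tau(y,y)=G_\tau\bigl[W_\tau\,\hat k_\tau(\cdot,y)\bigr](y)+O(\tau^{-N-2}).
\end{equation}

\smallskip\noindent
\emph{Step 2. The Green operator at high frequency.}
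We regard $\omega\ne0$ as a constant covector in our chart. Let $\omega^\sharp(x)$ be the dual vector and
$|\omega|(x)$ its length, both with respect to $g$. Then
$$
e^{-i\tau\omega\cdot x}A_\tau\,e^{i\tau\omega\cdot x}=\tau^2|\omega|^2-i\tau X_\omega+A_\tau\,,
\quad\text{where}\quad X_\omega=2\,\omega^\sharp\!\cdot\partial+\Delta(\omega\cdot x).
$$
Define differential operators by $T_{-1,\omega}=0$, $T_{0,\omega}=|\omega|^{-2}$ and
\begin{equation}\label{eq:rec}
T_{j,\omega}=|\omega|^{-2}\bigl(iX_\omega T_{j-1,\omega}-A_\tau T_{j-2,\omega}\bigr),\quad j\ge1 .
\end{equation}
The order of $T_{j,\omega}$ is at most $j$. It depends on $\tau$ only through a polynomial
dependence on $\lambda_\tau\,$. By induction,
\begin{equation}\label{eq:homog}
T_{j,l\omega}=l^{-2-j}\,T_{j,\omega}\quad\text{for }l>0 .
\end{equation}

Let $b$ be smooth with support in $\supp\chi$, and set
$u=e^{i\tau\omega\cdot x}\sum_{j=0}^{N+1}\tau^{-2-j}\,T_{j,\omega}b$. By \eqref{eq:rec},
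$A_\tau u=e^{i\tau\omega\cdot x}b+O(\tau^{-N-2})$. Since $u$ has compact support in $B$, we have
$G_\tau A_\tau u=u$. The terms with $j\ge N$ can be absorbed in the error, so that
$$
G_\tau\bigl[e^{i\tau\omega\cdot x}b\bigr]
=e^{i\tau\omega\cdot x}\sum_{j=0}^{N-1}\tau^{-2-j}\,T_{j,\omega}b+O(\tau^{-N-2})
$$
in the supremum norm. The error is controlled by finitely many derivatives of $b$.

We use this with $b=\chi\,\hat k_\tau(\cdot,y)$ and evaluate at $y\in B'$. Put
$$
c_{j,\omega,\tau}(y)=\bigl[T_{j,\omega}\,\hat k_\tau(\cdot,y)\bigr](y).
$$
Then \eqref{eq:diag} becomes, uniformly for $y \in B'$,
\begin{equation}\label{eq:modes}
\tfrac12\,\tau^r\,\hat k_\tau(y,y)=\sum_{\omega\in\Omega}e^{i\tau\omega\cdot y}
\sum_{j=0}^{N-1}\tau^{-2-j}\,c_{j,\omega,\tau}(y)+O(\tau^{-N-2}).
\end{equation}

\smallskip\noindent
\emph{Step 3. Separating frequencies and orders.}
Fix $\psi\in C_c^\infty(B')$ and $\omega\in\Omega$. Multiply \eqref{eq:modes} by
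$\psi(y)e^{-i\tau\omega\cdot y}$ and integrate with respect to Lebesgue measure. By
\eqref{eq:smooth}, each derivative of $\hat k_\tau(y,y)$ and of the $c_{j,\omega',\tau}$ is bounded on $\supp\psi$,
uniformly in $\tau$. Repeated integration by parts shows that the left hand side, in spite of the factor
$\tau^r$, contributes less than any power of $1/\tau$. The same holds for the terms with
frequency $\omega'\ne\omega$. What remains is
$$
\sum_{j=0}^{N-1}\tau^{-2-j}\int\psi\,c_{j,\omega,\tau}\,dy=O(\tau^{-N-2}).
$$
Now let $\omega\in\{1,\dots,N\}^d$. Then $l\omega\in\Omega$ for $l=1,\dots,N$, and by
\eqref{eq:homog},
$$
\sum_{j=0}^{N-1}l^{-2-j}\Bigl(\tau^{-2-j}\int\psi\,c_{j,\omega,\tau}\,dy\Bigr)=O(\tau^{-N-2}),
\qquad l=1,\dots,N .
$$
The matrix $(l^{-2-j})_{l,j}$ is of Vandermonde type and invertible. Hence
$\int\psi\,c_{j,\omega,\tau}\,dy=O(\tau^{j-N})\to0$ for each $j<N$. We pass to the limit by
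\eqref{eq:smooth}. As $\psi$ is arbitrary,
\begin{equation}\label{eq:vanish}
\bigl[T_{j,\omega}\,k(\cdot,y)\bigr](y)=0\quad\text{for }y\in B',\ j<N,\ \omega\in\{1,\dots,N\}^d,
\end{equation}
where $T_{j,\omega}$ is now formed with $\lambda$ in the place of $\lambda_\tau\,$.

\smallskip\noindent
\emph{Step 4. The leading Taylor term.}
Fix $y\in B'$. Suppose that the Taylor series of $k(\cdot,y)$ at $y$ starts with a non-zero
homogeneous polynomial $Y$ of degree $j<N$. Let $\Delta_0$ be the principal part of $\Delta$,
frozen at $y$. The term of lowest degree in $(L-\lambda)k(\cdot,y)=0$ gives $\Delta_0Y=0$.

Only the part of $T_{j,\omega}$ of order exactly $j$, frozen at $y$, contributes to
\eqref{eq:vanish}. By \eqref{eq:rec} and induction, this part equals
$(2i)^j|\omega|^{-2j-2}(\omega^\sharp\!\cdot\partial)^j$ plus a multiple of $\Delta_0\,$. Since
$(\omega^\sharp\!\cdot\partial)^jY=j!\,Y(\omega^\sharp)$, we find that $Y(\omega^\sharp)=0$ for all
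$\omega\in\{1,\dots,N\}^d$. A polynomial of degree less than $N$ which vanishes on this grid is
zero. As $\omega\mapsto\omega^\sharp(y)$ is a linear isomorphism, $Y=0$, a contradiction.
\end{proof}

\section{Generic uniqueness of the ground kernel}\label{sec:generic}

\noindent\textbf{A. Two families of perturbations}
\\[5pt]
We treat potentials and conformal changes together. Put $a=(d-2)/2$. For $f\in C^\infty(M)$,
we define a perturbed parameter $\theta^f$ and a linear operator $\Lambda=\Lambda_\theta$ in one of two ways.
\begin{itemize}
\item[(I)] For any $\theta=(g,V)$, let $\theta^f=(g,V+f)$ and $\Lambda f=f$.
\item[(II)] For $\theta=(g,0)$ with $\lambda(\theta)>0$, let $\theta^f=(e^{2f}g,0)$ and
$\Lambda f=a\,\Delta f-2\lambda f$.
\end{itemize}
A \emph{slice} is a set $\Sl=\{\theta^f:f\in C^\infty(M)\}$ of either type. It is homeomorphic
to $C^\infty(M)$, hence a Baire space. Any of its elements can serve as the base point, because
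$(\theta^f)^{f'}=\theta^{f+f'}$. In case (II), the Rayleigh quotients of $\theta$ and $\theta^f$
differ by a factor between $e^{-2d\|f\|_\infty}$ and $e^{2d\|f\|_\infty}$, so that $\lambda>0$ on the whole
slice. In both cases,
\begin{equation}\label{eq:lip}
|\lambda(\theta^f)-\lambda(\theta)|\le C\,\|f\|_\infty\quad\text{for }\|f\|_\infty\le1,
\end{equation}
with $C$ locally bounded in $\theta$.

The operator $\Lambda$ is a continuous bijection of $C^\infty(M)$, and
\begin{equation}\label{eq:inv}
\|\Lambda^{-1}W\|_{C^m}\le C_m\,\|W\|_{C^{m+1}}\,.
\end{equation}
This is trivial in case (I), and in case (II) for $d=2$. For $d\ge3$, it follows from Schauder
estimates, as $-\Lambda$ is then a strictly positive elliptic operator on $M$.

\begin{lem}\label{lem:reduce}
Fix $\theta$. Put $\varphi_f=1$ in case \emph{(I)} and $\varphi_f=e^{af}$ in case \emph{(II)}. For
$\|f\|_{C^1}\le1$ there is $R_f\in C^\infty(M)$ with $\|R_f\|_\infty\le C\|f\|_{C^1}^2$ such that
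$$
L_f=L-\lambda(\theta^f)+\Lambda f+R_f
$$
has the following properties: $L_f\ge0$, and $L_f\bigl(\varphi_f\,h(\cdot,y)\bigr)=0$ for all
$h\in\GG(\theta^f)$ and $y \in \wM$.
\end{lem}

\begin{proof}
In case (I), take $R_f=0$. In case (II), write $\lambda^f=\lambda(\theta^f)$. The Laplacian of
$e^{2f}g$ is $\Delta^fu=e^{-2f}(\Delta u+2a\,\nabla f\cdot\nabla u)$. Hence
$$
e^{(a+2)f}\bigl(-\Delta^f-\lambda^f\bigr)u
=\bigl(-\Delta+a\,\Delta f+a^2|\nabla f|^2-\lambda^fe^{2f}\bigr)(e^{af}u).
$$
The operator on the right is $L_f$ if we set
$R_f=a^2|\nabla f|^2+2\lambda f-\lambda^f(e^{2f}-1)$. The bound on $R_f$ follows from
\eqref{eq:lip}, and the assertion on $h$ is clear. The volume of $e^{2f}g$ is $e^{(2a+2)f}dv$. Thus the quadratic form
of $L_f$ at $e^{af}u$ equals that of $-\Delta^f-\lambda^f$ at $u$, which is non-negative.
\end{proof}

\noindent\textbf{B. The diagonal}

\begin{pro}\label{pro:diagonal}
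For all $\theta$ outside a meagre subset of a slice $\Sl$, all elements of $\GG(\theta)$ have the same
diagonal.
\end{pro}

\begin{proof}
For $f\in C^\infty(M)$ and $\ep>0$, let $\mathcal A_{f,\ep}$ be the set of $\theta\in\Sl$ for which
there are $h_1,h_2\in\GG(\theta)$ with
$$
\Bigl|\int_M(\Lambda_\theta f)\,(\bar h_1-\bar h_2)\,dv\Bigr|\ge\ep .
$$
It is closed by Lemma~\ref{lem:compact}.

Let $\theta\in\Sl$ and $h\in\GG(\theta)$. Since $L_{sf}\ge0$ for small $|s|$,
Definition~\ref{def:ground}(iii) gives
$$
\lambda(\theta^{sf})\le\lambda(\theta)+s\int_M(\Lambda_\theta f)\,\bar h\,dv+O(s^2).
$$
If $s\mapsto\lambda(\theta^{sf})$ is differentiable at $0$, then the integral equals the derivative. It
is then the same for all $h$, and $\theta\notin\mathcal A_{f,\ep}\,$. By \eqref{eq:lip}, that
function is locally Lipschitz, hence differentiable almost everywhere. Changing the base point, we see that
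$\theta^{sf}\notin\mathcal A_{f,\ep}$ for almost every $s$. So $\mathcal A_{f,\ep}$ has empty interior.

Let $f$ run through a countable dense subset of $C^\infty(M)$, and $\ep$ through the numbers $1/n$. Outside
the union of the corresponding sets, $\bar h_1-\bar h_2$ is orthogonal to the range of
$\Lambda_\theta\,$, which is all of $C^\infty(M)$.
\end{proof}

\noindent\textbf{C. From the diagonal to the kernel}
\\[5pt]
We fix a metric $\dist$ for locally uniform convergence on $\wM\times\wM$. We shall use the strong
unique continuation theorem of {\sc Aronszajn}~\cite{Ar}: on a connected smooth Riemannian manifold, a
solution of $(L-\lambda)u=0$ which vanishes to infinite order at one point is identically zero.

\begin{pro}\label{pro:offdiag}
For all $\theta$ outside a meagre subset of a slice $\Sl$, two elements of $\GG(\theta)$ with the
same diagonal are equal.
\end{pro}

\begin{proof}
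Let $\mathcal B_\ep$ be the set of $\theta\in\Sl$ for which there are $h_1,h_2\in\GG(\theta)$ with
$\bar h_1=\bar h_2$ and $\dist(h_1,h_2)\ge\ep$. It is closed by Lemma~\ref{lem:compact}, and it
suffices to show that it has empty interior for each $\ep>0$. Suppose that $\theta$ is an interior point. Then there is
$m\ge2$ such that $\theta^f\in\mathcal B_\ep$ for all smooth $f$ with sufficiently small $C^m$ norm.

Choose $B$, $B'$ and $\chi$ as in \S\ref{sec:osc}, and fix $N$. We regard the function $W_\tau$ of
\eqref{eq:W} as a function on $M$, and put
$$
r=\max\{m+2,\,N+6\},\qquad f_\tau=\tau^{-r}\,\Lambda^{-1}W_\tau\,.
$$
By \eqref{eq:inv}, $\|f_\tau\|_{C^m}=O(\tau^{m+1-r})\to0$ and $\|f_\tau\|_{C^1}=O(\tau^{2-r})$. In the notation of
Lemma~\ref{lem:reduce},
$$
L_{f_\tau}=L-\lambda(\theta^{f_\tau})+\tau^{-r}W_\tau+R_{f_\tau}\,,\qquad
\|R_{f_\tau}\|_\infty=O(\tau^{4-2r})=O(\tau^{-r-N-2}).
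$$
For large $\tau$ there are $h_{1,\tau},h_{2,\tau}\in\GG(\theta^{f_\tau})$ with equal diagonals and
distance at least $\ep$. By Lemma~\ref{lem:compact}, $\lambda(\theta^{f_\tau})\to\lambda$, and along some
sequence $\tau\to\infty$ these kernels converge to $h_1^N,h_2^N\in\GG(\theta)$ with
$\dist(h_1^N,h_2^N)\ge\ep$. The kernels
$$
k_\tau(x,y)=\varphi_{f_\tau}(x)\,\varphi_{f_\tau}(y)\,\bigl(h_{1,\tau}-h_{2,\tau}\bigr)(x,y)
$$
satisfy all hypotheses of Proposition~\ref{pro:osc}, and their limit is $h_1^N-h_2^N$. Consequently,
for every $y\in B'$, the derivatives of $(h_1^N-h_2^N)(\cdot,y)$ of order less than $N$ vanish at $y$.

Now let $N\to\infty$. The parameter $\theta$ is fixed, so that by Lemma~\ref{lem:compact} a subsequence of the
pairs $(h_1^N,h_2^N)$ converges with all derivatives to a pair $(h_1,h_2)$ of ground kernels with
$\dist(h_1,h_2)\ge\ep$. Put $k=h_1-h_2\,$. For $y\in B'$, the solution $k(\cdot,y)$ vanishes to
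infinite order at $y$, and hence on all of $\wM$. By symmetry, for every $x\in\wM$, the solution
$k(x,\cdot)$ vanishes on $B'$, and hence everywhere. Thus $h_1=h_2\,$, a contradiction.
\end{proof}

\begin{proof}[\rm\textbf{Proof of Theorem \ref{thm:main}}]
Let $\mathcal U$ be the set of parameters with exactly one ground kernel. By
Lemma~\ref{lem:limit}, $\GG(\theta)$ is never empty, and the asserted convergence holds on
$\mathcal U$. By Lemma~\ref{lem:compact}, the parameters for which $\GG(\theta)$ has diameter at least
$1/n$ form a closed set. So $\mathcal U$ is a $G_\delta$ set. By Propositions~\ref{pro:diagonal}
and~\ref{pro:offdiag} and Baire's theorem, it is dense in every slice.

The slices of type (I) give (b). For (a), let $V=0$. A conformal class is either a slice of type
(II), or else $\lambda=0$ throughout the class, and then the class is contained in $\mathcal U$ by
Lemma~\ref{lem:zero}. Thus $\mathcal U$ is dense in each conformal class, and therefore in the
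space of all metrics.
\end{proof}

\section{Final remarks}\label{sec:final}

For $V=0$, the ratio limit \eqref{eq:davies} governs the convergence of long Brownian bridges to the
infinite Brownian loop of \cite{ABJ}. Theorem~\ref{thm:main} provides that limit for generic metrics on
every normal covering of a closed manifold. By Baire's theorem, countably many coverings of $M$ can be handled at
the same time.

Both main theorems are generic statements, and we do not claim that their exceptional sets are
empty. In particular, they do not decide the matter for a prescribed metric, or for simple random walk on a prescribed
Cayley graph. For walks with a fixed finite support we have obtained the ratio limits only on
that support. The argument of \S\ref{sec:osc} needs arbitrarily high frequencies as well as unique
continuation, and neither is available in that setting.

\begin{que}
(a) For which groups and finite sets $S$ does Lebesgue almost every walk with support $S$
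satisfy \eqref{eq:rl} on all of $\Gamma$?
\\[5pt]
(b) Theorem~\ref{thm:groups} needs no symmetry. Does Theorem~\ref{thm:main} extend to operators
with a generic periodic drift?
\\[5pt]
(c) Does almost every symmetric walk with full support have only one conformal measure on its
$\rho\,$-Martin boundary?
\end{que}

\begin{thebibliography}{99}

\bibitem{ABJ} J.-Ph. Anker, Ph. Bougerol and Th. Jeulin, \emph{The infinite Brownian loop on a
symmetric space}, Rev. Mat. Iberoam. 18 (2002), 41--97.

\bibitem{Ar} N. Aronszajn, \emph{A unique continuation theorem for solutions of elliptic partial
differential equations or inequalities of second order}, J. Math. Pures Appl. 36 (1957), 235--249.

\bibitem{Av} A. Avez, \emph{Limite de quotients pour des marches al\'eatoires sur des groupes},
C. R. Acad. Sci. Paris S\'er. A 276 (1973), 317--320.

\bibitem{Da} E. B. Davies, \emph{Non-Gaussian aspects of heat kernel behaviour},
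J. London Math. Soc. (2) 55 (1997), 105--125.

\bibitem{Dor} A. Dor-On, \emph{Toeplitz quotient C*-algebras and ratio limits for random walks},
arXiv:2104.11565.

\bibitem{DDG} A. Dor-On, M. Dussaule and I. Gekhtman, \emph{Ratio-limit boundaries for random walks
on relatively hyperbolic groups}, arXiv:2303.10769.

\bibitem{DS} R. Dougall and R. Sharp, \emph{A non-symmetric Kesten criterion and ratio limit theorem
for random walks on amenable groups}, arXiv:2309.01766.

\bibitem{Dus} M. Dussaule, \emph{Local limit theorems in relatively hyperbolic groups II: the
non-spectrally degenerate case}, arXiv:2004.13986.

\bibitem{Ge} P. Gerl, \emph{Wahrscheinlichkeitsma{\ss}e auf diskreten Gruppen},
Arch. Math. 31 (1978), 611--619.

\bibitem{Gou} S. Gou\"ezel, \emph{Local limit theorem for symmetric random walks in
Gromov-hyperbolic groups}, J. Amer. Math. Soc. 27 (2014), 893--928.

\bibitem{Gr} R. B. Griffiths, \emph{A proof that the free energy of a spin system is extensive},
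J. Math. Phys. 5 (1964), 1215--1222.

\bibitem{Is} R. B. Israel, \emph{Convexity in the Theory of Lattice Gases},
Princeton Univ. Press, 1979.

\bibitem{Ki} J. F. C. Kingman, \emph{A convexity property of positive matrices},
Quart. J. Math. 12 (1961), 283--284.

\bibitem{Ko} G. Kozma, \emph{A graph counterexample to Davies' conjecture},
Rev. Mat. Iberoam. 30 (2014), 1--12.

\bibitem{La} S. P. Lalley, \emph{Finite range random walk on free groups and homogeneous trees},
Ann. Probab. 21 (1993), 2087--2130.

\bibitem{LL} F. Ledrappier and S. Lim, \emph{Local limit theorem in negative curvature},
Duke Math. J. 170 (2021), 1585--1681.

\bibitem{Li} B. Li, \emph{A two-ended warped product manifold does not satisfy the strong ratio limit
property}, arXiv:2611.39394.

\bibitem{Ma} R. Ma\~n\'e, \emph{Generic properties and problems of minimizing measures of Lagrangian
systems}, Nonlinearity 9 (1996), 273--310.

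\bibitem{Pi} Y. Pinchover, \emph{On Davies' conjecture and strong ratio limit properties for the heat
kernel}, arXiv:math/0504344.

\bibitem{PS} Y. Privat and M. Sigalotti, \emph{The squares of the Laplacian-Dirichlet eigenfunctions
are generically linearly independent}, ESAIM Control Optim. Calc. Var. 16 (2010), 794--805.

\bibitem{TY} Z. Tao and M. Yang, \emph{Band edges of periodic Schr\"odinger operators are generically
isolated and nondegenerate}, arXiv:2608.30189.

\bibitem{Uh} K. Uhlenbeck, \emph{Generic properties of eigenfunctions},
Amer. J. Math. 98 (1976), 1059--1078.

\bibitem{WMarkov} W. Woess, \emph{Denumerable Markov Chains}, European Math. Soc., 2009.

\bibitem{Wo} W. Woess, \emph{Ratio limits and Martin boundary}, arXiv:2104.11477.

\end{thebibliography}

\end{document}
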